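\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper,textwidth=15cm,textheight=24cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\bh}{\mathbf h}
\newcommand{\bG}{\mathbf G}
\newcommand{\bL}{\mathbf L}
\newcommand{\bN}{\mathbf N}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Inc}{\mathrm{Inc}}
\newcommand{\Tcan}{T_{\mathrm{can}}}
\newcommand{\m}{^{-1}}
\newcommand{\grp}[1]{\langle #1\rangle}

\title{Splittings and isomorphisms of relatively hyperbolic groups}
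\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We solve the isomorphism problem for groups which are hyperbolic relative to virtually polycyclic subgroups, with arbitrary torsion. More generally, consider the problem of deciding whether some isomorphism carries given tuples to conjugates of given tuples. We show that its solvability passes from parabolic subgroups to relatively hyperbolic groups, provided that one can decide whether a finitely generated parabolic subgroup is finite. Parabolic subgroups need not be residually finite or coherent.

For groups with no elementary splitting, a solution to the word problem suffices to list all isomorphisms respecting the parabolic structures. The main tool is an effective form of Paulin's theorem, obtained by combining Rips theory with the completeness theorem of first-order logic. It also allows us to compute the canonical JSJ decomposition in the presence of torsion.
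\end{abstract}

\section{Introduction}

Our subject is Dehn's isomorphism problem for relatively hyperbolic groups. Its connection with splittings was discovered by Sela \cite{Sel95}, who solved it for rigid torsion-free hyperbolic groups. Solutions followed for limit groups \cite{BKM07}, for torsion-free hyperbolic and toral relatively hyperbolic groups \cite{DGr08}, and for all hyperbolic groups \cite{DG11}. The general plan is to compute a canonical JSJ decomposition, to list the isomorphisms between rigid vertex groups, and to decide whether isomorphisms of vertex groups can be glued together.

For an arbitrary relatively hyperbolic group, the structure theory behind this plan is due to Guirardel and Levitt \cite{GL15}: in the one-ended case there is a canonical splitting over \emph{elementary} (virtually cyclic or parabolic) subgroups, and only finitely many outer automorphisms of a rigid vertex group preserve its peripheral structure. Their proofs are not effective. In \cite{Sel95,DGr08,DG11} effectiveness comes from solving equations, which is already impossible in nilpotent groups \cite{Rom77}. Using Dehn fillings instead, Dahmani and Guirardel \cite{DG18} treated rigid groups with residually finite parabolic subgroups. Dahmani and Touikan \cite{DT19} then solved the isomorphism problem for virtually torsion-free groups with nilpotent parabolic subgroups. They left open the case of virtually nilpotent or virtually polycyclic parabolic subgroups, and that of unrestricted torsion. We settle both.

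\begin{thm}[see Corollary \ref{cor_poly}]\label{i_poly}
There is an algorithm which, given finite presentations of two groups that are hyperbolic relative to virtually polycyclic subgroups, decides whether they are isomorphic.
\end{thm}

This covers all geometrically finite groups of isometries of Hadamard manifolds of pinched negative curvature \cite{Bow95}, and all CAT(0) groups with isolated flats \cite{HK05}.

Theorem \ref{i_poly} is an instance of a general reduction. A \emph{marking} of a group is a finite sequence $\bh=(h_1,\dots,h_q)$ of finite tuples of elements. The \emph{marked isomorphism problem} asks, for two marked groups, whether some isomorphism sends each $h_j$ to a conjugate of $h'_j$. It combines the isomorphism problem and the mixed Whitehead problem of \cite{DT19}.

\begin{thm}[see Section \ref{s_iso}]\label{i_main}
Let $\cC$ be a class of infinite finitely presented groups in which
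\begin{enumerate}
\item[(a)] the marked isomorphism problem is solvable;
\item[(b)] one can decide whether a finite subset generates a finite subgroup.
\end{enumerate}
Let $G$ and $G'$ be hyperbolic relative to groups $P_1,\dots,P_n$ and $P'_1,\dots,P'_n$ in $\cC$, and let $\bh,\bh'$ be markings. One can decide whether there is an isomorphism $G\to G'$ sending each $P_i$ to a conjugate of $P'_i$ and each $h_j$ to a conjugate of $h'_j$.
\end{thm}

The input consists of finite presentations of all these groups, the inclusion maps, the markings, and solutions to the word problem in $G$ and $G'$.

Condition (a) is necessary, since a group is hyperbolic relative to itself. Condition (b) follows from (a) if the groups in $\cC$ are torsion-free, or if the order of their finite subgroups has a computable bound. The closest earlier statement is the main theorem of \cite{DT19}, which has no markings in its conclusion. Besides (a), it requires that $G$ be virtually torsion-free, and that the parabolic groups lie in a subgroup-closed class of residually finite, effectively coherent groups with solvable generation problem, algorithmically bounded torsion, and computable finite quotients detecting the torsion of their outer automorphism groups.

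To deduce Theorem \ref{i_poly} we verify (a) for virtually polycyclic groups (Theorem \ref{thm_poly}). Without markings this is a theorem of Segal \cite{Seg90}; for nilpotent groups it is proved in \cite{GS80,DT19}.

\medskip
Say that a non-elementary group $G$, hyperbolic relative to $\cP$, is \emph{rigid} if it has no splitting over an elementary subgroup relative to $\cP$. For rigid groups neither (a) nor (b) is needed.

\begin{thm}[see Corollaries \ref{cor_semi} and \ref{cor_rigid}]\label{i_rigid}
Consider relatively hyperbolic groups given by a finite presentation, a solution to the word problem, and generators of the parabolic subgroups. There is a procedure which stops exactly on the rigid ones. Given two rigid groups, one can list all isomorphisms $(G,\cP)\to(G',\cP')$ up to conjugacy. In particular, the finite group $\Out(G;\cP)$ is computable.
\end{thm}

Our methods also find splittings. This was known for hyperbolic groups \cite{DG11,Bar18}, and for relatively hyperbolic groups under restrictions on torsion \cite{Tou18,DT19}.

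\begin{thm}[see Theorem \ref{thm_jsj}, Proposition \ref{prop_sd} and Corollary \ref{cor_dec}]\label{i_jsj}
Let $(G,\cP)$ be given as in Theorem \ref{i_rigid}, with parabolic subgroups satisfying (b). One can compute a Stallings--Dunwoody decomposition relative to $\cP$. If $G$ is non-elementary and one-ended relative to $\cP$, one can compute its canonical JSJ decomposition, with a terminal vertex added for each $P_i$ which is not already a vertex group. If one can also decide whether a finite set generates $P_i$, then rigidity is decidable.
\end{thm}

The last assertion answers a question of \cite{DT19}.

\medskip
We now describe the method. Since isomorphisms can be enumerated, the difficulty is to certify that there is none. An isomorphism $G\to G'$ makes $G$ act on a hyperbolic graph attached to $G'$, and one wants a computable bound $L$ for the displacement of the generators of $G$. If $G$ is rigid a bound exists, for otherwise the Bestvina--Paulin method \cite{Pau91} gives an action on an $\R$-tree, and \cite{GL15} turns this action into a splitting.

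Our observation is that this argument uses only first-order properties of the action, provided that distances are allowed to lie in an arbitrary ordered field. These properties can be enumerated, and they involve $G'$ only through a few integers. By the compactness and completeness theorems, some bound $L$ is a \emph{formal consequence} of them, and one finds it by enumerating proofs. This way of extracting computable bounds is classical in the model theory of fields, where it goes back to Robinson \cite{Rob55}. We are not aware of a previous application to Paulin's argument. It uses no equations in groups and no finite quotients, even when $G$ is hyperbolic. It gives no estimate of running time.

The remainder of the proof follows the plan of \cite{DGr08,DG11,DT19}, with two complications. Torsion forces us to handle orbifolds with mirrors when recognizing the JSJ decomposition. Edge groups may be infinitely presented and have unsolvable membership problem, so we only list \emph{candidate} isomorphisms between rigid vertex groups; hypothesis (a) certifies them at the moment of gluing. The main theorem of \cite{DG11} is used only for virtually free groups and virtual surface groups.

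Section \ref{s_prel} fixes terminology. Section \ref{s_rh} contains algorithms in relatively hyperbolic groups, and states the effective version of Paulin's theorem (Theorem \ref{thm_eff}). We characterize and compute the canonical JSJ decomposition in Section \ref{s_jsj}, and prove Theorem \ref{i_main} in Section \ref{s_iso}. Polycyclic groups are treated in Section \ref{s_poly}. The proof of Theorem \ref{thm_eff} is given in Section \ref{s_eff}.

\section{Preliminaries}\label{s_prel}

A property is \emph{semi-decidable} if there is a procedure which stops exactly when it holds.

\subsection{Marked groups}

Given a marking $\bh$, we write $H_j=\grp{h_j}$ and $\cH=\{H_1,\dots,H_q\}$. If $\cP=(P_1,\dots,P_n)$ is a family of subgroups, an \emph{isomorphism} $(G,\cP,\bh)\to(G',\cP',\bh')$ is one as in Theorem \ref{i_main}.

Two tuples $a,b$ of a group are conjugate if and only if the markings $(a,a)$ and $(a,b)$ are isomorphic. Thus a solution to the marked isomorphism problem solves the conjugacy problem for tuples.

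\begin{thm}[{\cite[Theorem 8.1]{DG11}}]\label{thm_DG}
The marked isomorphism problem is solvable for hyperbolic groups.
\end{thm}

We also use the following standard algorithms (see \cite[Section 2]{DG11}). One can list the finite subgroups of a hyperbolic group up to conjugacy, compute the index of a subgroup of a virtually cyclic group, and list up to conjugacy the finitely many isomorphisms between two virtually cyclic groups.

\subsection{Splittings}

Trees are simplicial, with an action of $G$ which need not be minimal. A tree is \emph{relative} to a family of subgroups if they are all elliptic. It \emph{dominates} another tree if its vertex stabilizers are elliptic in that tree. The group $G$ \emph{splits} if it acts on a tree with no global fixed point, and it is \emph{one-ended} relative to a family if it does not split over finite groups relative to it. We denote by $\Inc_v$ a set of representatives for the stabilizers of edges at $v$, one for each $G_v$-orbit.

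We need a finite description of splittings whose vertex groups may be infinitely presented. Let $G$ be finitely presented. A \emph{diagram} for $G$ consists of a finite connected graph $\Lambda$ with a maximal subtree $\Lambda_0$, a finite presentation $\grp{S_v\mid R_v}$ for each vertex, a tuple $S_e$ of letters of $S_v$ for each oriented edge $e$ with origin $v$, and an isomorphism
\[
G\simeq\grp{\,S_v,\ t_e\mid R_v,\ \ t_{\bar e}=t_e\m,\ \ t_eS_{\bar e}t_e\m=S_e,\ \ t_e=1\text{ for }e\subset\Lambda_0\,}.
\]
Let $G_v$ and $G_e$ be the subgroups of $G$ generated by $S_v$ and $S_e$.

\begin{lem}\label{lem_diag}
$G$ is the fundamental group of the graph of groups $(G_v,G_e)$. If $\grp{S_v\mid R_v}\to G_v$ factors through a quotient $\tilde G_v$, and $\tilde G_v\to G_v$ is injective on each subgroup $\grp{S_e}$, then $\tilde G_v=G_v$.
\end{lem}

\begin{proof}
Choose such a quotient for each $v$, possibly $G_v$ itself, and let $\tilde G$ be the fundamental group of the graph of groups $(\tilde G_v,G_e)$. There are natural epimorphisms $G\to\tilde G\to G$ whose composition is the identity, and $\tilde G_v$ embeds in $\tilde G$.
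\end{proof}

In particular, $G_v$ is presented by $R_v$ together with all relations satisfied by the individual tuples $S_e$.

Diagrams can be enumerated. Every decomposition of $G$ as a finite graph of groups with finitely generated edge groups comes from a diagram: its vertex groups are finitely generated, and finitely many of their relations suffice to present $G$. A tuple, or a finitely generated subgroup, is \emph{placed at $v$} if a conjugate of it has been written in the alphabet $S_v$. We then identify it with this conjugate.

\subsection{Fuchsian pairs}

Let $R$ be a group which is not virtually cyclic, acting properly and cocompactly on a convex subset $\tilde\Sigma\subset\mathbb H^2$ bounded by a possibly empty family of disjoint geodesics. Stabilizers of boundary lines are \emph{boundary subgroups}. If $\cB$ represents their conjugacy classes, we call $(R,\cB)$ a \emph{Fuchsian pair}. The kernel of the action is the \emph{fiber}. It is the maximal finite normal subgroup of each boundary subgroup.

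An \emph{essential geodesic} is an interior line with cocompact stabilizer whose distinct translates are disjoint. An invariant family of disjoint essential geodesics has a dual tree, possibly with inversions, whose vertices are the complementary regions. We use the following facts about the orbifold $\Sigma=\tilde\Sigma/R$, for which mirrors are allowed \cite[Section 5.1]{GL17}.
\begin{enumerate}
\item[(F1)] $R$ is one-ended relative to $\cB$, but not relative to a proper subfamily of $\cB$.
\item[(F2)] Up to subdivision, a non-trivial minimal $R$-tree relative to $\cB$ with virtually cyclic edge stabilizers is dual to a family of essential geodesics.
\item[(F3)] If there is an essential geodesic, every element of infinite order lying in no boundary subgroup is hyperbolic in one of these trees.
\item[(F4)] The orbifolds with no essential geodesic form an explicit list, which is finite once the orders of the isotropy groups are bounded.
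\end{enumerate}

The extensions of a given orbifold group by finite groups of bounded order may be listed, by choosing the action of each generator and the value of each relator. So Fuchsian pairs can be enumerated, and those with no essential geodesic and with finite subgroups of order at most a given bound lie in a computable finite list.

\section{Relatively hyperbolic groups}\label{s_rh}

Let $G$ be hyperbolic relative to $\cP=(P_1,\dots,P_n)$. We always take the $P_i$'s infinite and finitely generated. They form an almost malnormal family of maximal elementary subgroups.

We say that a pair $(G,\cP)$ is \emph{given} if we have a finite generating set $S$ containing a generating set $S_i$ of each $P_i$, a solution to the word problem, and finitely many relators which present $G$ together with all relations satisfied by the individual sets $S_i$. Any finite presentation provides such relators, but $G$ need not be finitely presented in this section.

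\subsection{The cusped graph}

The cusped graph $X$ of \cite{GM08} is obtained from the Cayley graph by attaching a horoball to each coset $gP_i$. The horoball has vertex set $gP_i\times\mathbb N$, and the second coordinate is the \emph{depth}. Its edges join $(a,k)$ to $(a,k+1)$, and to $(b,k)$ if $a\m b$ has $S_i$-length at most $2^k$. Relative hyperbolicity means that $X$ is hyperbolic.

The graph $X$ is locally finite, and its balls are computable. The group $G$ acts freely on vertices, with finitely many orbits at each depth. We denote the identity vertex by $o$. An element moving a vertex by less than its depth preserves the horoball containing it.

A graph is \emph{$\delta$-hyperbolic} if all its points satisfy
\begin{equation}\label{eq_four}
d(x,y)+d(z,w)\le\max\{d(x,z)+d(y,w),\,d(x,w)+d(y,z)\}+2\delta .
\end{equation}

\begin{lem}[compare \cite{DG13}]\label{lem_delta}
Relative hyperbolicity of a given pair is semi-decidable. When it holds, one can compute an integer $\delta$ such that $X$ is $\delta$-hyperbolic.
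\end{lem}

\begin{proof}
Horoballs are uniformly hyperbolic, and become simply connected when loops of length at most $5$ are filled \cite[Section 3]{GM08}. So $X$ becomes simply connected when loops of a known bounded length are filled. By the Cartan--Hadamard theorem \cite[Theorem A.1]{Cou14}, it suffices to find $\delta_0$ such that all balls of radius $\sigma$ are $\delta_0$-hyperbolic, where $\sigma$ and the resulting $\delta$ are explicit functions of $\delta_0$ and of this length. Balls centered at depth greater than $2\sigma$ are isometric to balls in a horoball. The other centers form finitely many orbits, so the condition can be tested for each large $\delta_0$ in turn.
\end{proof}

Inequality \eqref{eq_four} implies, by induction, that a sequence with
\[d(x_{k-1},x_{k+1})\ge\max\{d(x_{k-1},x_k),d(x_k,x_{k+1})\}+2\delta+a\]
for all $k$ and some $a>0$ satisfies $d(x_0,x_k)\ge ka$. In particular, the stable translation length $\tau(g)$ of an isometry satisfies
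\begin{equation}\label{eq_tau}
d(x,g^2x)\le d(x,gx)+\tau(g)+2\delta .
\end{equation}

A subgroup of $G$ with no loxodromic element is finite or parabolic. A non-elementary subgroup contains two loxodromic elements with no common fixed point at infinity.

\begin{lem}\label{lem_types}
For a finitely generated subgroup $H$ of a given relatively hyperbolic group, each of the following is semi-decidable: being finite, being parabolic, containing a loxodromic element, being virtually cyclic, being non-elementary. If $H$ is infinite and virtually cyclic, one can find a presentation of $H$.
\end{lem}

\begin{proof}
The first two are clear. For the third, search for $g\in H$ with $d(o,g^2o)>d(o,go)+2\delta$. For the fourth, search for a virtually cyclic group mapping onto $H$. If $H$ is infinite, such a map is an isomorphism as soon as it is injective on the maximal finite normal subgroup.

For the fifth, search for $a,b\in H$ such that $d(o,uvo)>\max\{d(o,uo),d(o,vo)\}+2\delta$ for all reduced words $uv$ of length $2$ in $a^{\pm1},b^{\pm1}$. Such elements freely generate a group whose non-trivial elements are loxodromic. Conversely, high powers of independent loxodromic elements have this property.
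\end{proof}

\subsection{Tame actions}\label{ss_tame}

For a finite set $B$ of isometries, write $|B|_x=\max_{b\in B}d(x,bx)$. We fix a universal integer $c\geq1$ for which the following standard facts hold in all $\delta$-hyperbolic graphs \cite{CDP90,Pau91}.
\begin{enumerate}
\item[(H1)] If $z$ lies on a geodesic $[x,y]$, then $|B|_z\le\max\{|B|_x,|B|_y\}+c\delta$.
\item[(H2)] For each finite group $A$ of isometries, some vertex $x$ satisfies $|A|_x\le c(\delta+1)$.
\item[(H3)] If $d(x,y)>c(|B|_x+|B|_y+\delta+1)$, all commutators of two elements of $B$ move both endpoints of a middle edge of $[x,y]$ by at most $c\delta$.
\end{enumerate}

\begin{dfn}
An action of a relatively hyperbolic group on a graph is \emph{$(\delta,M)$-tame} if the graph is $\delta$-hyperbolic and, for each edge, the set of elements moving both endpoints by at most $c\delta$ has cardinality at most $M$ or generates an elementary subgroup.
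\end{dfn}

A tree with elementary edge stabilizers is $(0,0)$-tame. The cusped graph is $(\delta,M)$-tame with $M$ computable: take the largest cardinality of a ball of radius $c\delta$ centered at depth at most $c\delta$.

Call a finite subset $B$ \emph{$M$-wide} if the commutators of pairs of elements of $B$ form a set of cardinality greater than $M$ which generates a non-elementary subgroup. This is semi-decidable, and every non-elementary subgroup contains such a set. By (H3), an $M$-wide set satisfies
\begin{equation}\label{eq_wide}
d(x,y)\le c\,(|B|_x+|B|_y+\delta+1)
\end{equation}
for all vertices $x,y$ of a $(\delta,M)$-tame action.

\begin{lem}\label{lem_conj}
Given tuples $h,h'$ of $G$ with $\grp h$ non-elementary, the set of $g$ such that $ghg\m=h'$ is finite and computable.
\end{lem}

\begin{proof}
Find an $M$-wide set $B$ of words in $h$, and let $B'$ consist of the same words in $h'$. Then $|B|_{g\m o}=|B'|_o$, so \eqref{eq_wide} bounds $d(o,g\m o)$.
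\end{proof}

\subsection{Finite subgroups}

The first assertion below is an effective form of part of \cite[Lemma 3.1]{GL15}.

\begin{lem}\label{lem_fin}
Let $(G,\cP)$ be a given relatively hyperbolic group.
\begin{enumerate}
\item One can compute $M_0$ such that each finite subgroup of order greater than $M_0$ lies in exactly one maximal parabolic subgroup.
\item Assume that conjugacy of tuples is decidable in each $P_i$, and let $h$ generate a finite group. One can decide whether $h$ is conjugate to a given tuple. The conjugates of $h$ lying in $P_i$ form finitely many $P_i$-conjugacy classes, and one can compute representatives.
\end{enumerate}
\end{lem}

\begin{proof}
Put $r_0=c(\delta+1)$ and $r=4r_0$. A \emph{center} for a finite subgroup $A$ is a vertex $x$ with $|A|_x\le3r_0$ whose depth is $0$ or greater than $r$. Every $A$-invariant horoball contains a center of depth greater than $r$, since far points of a vertical ray are moved by at most $1$. If there is no invariant horoball, the vertex provided by (H2) has depth at most $r_0$, so there is a center of depth $0$. By (H1), $|A|_z\le r$ along any geodesic joining two centers.

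Thus, unless $A$ preserves exactly one horoball, it moves a vertex of depth $0$ by at most $r$. This proves Assertion 1, with $M_0$ the number of vertices in the ball $B(o,r)$.

For Assertion 2, first note that membership in $P_i$ is decidable. Indeed, by (H1), $g\in P_i$ if and only if $g$ moves the vertex $(1,k)$ of the horoball of $P_i$ by less than $k$, where $k=d(o,go)+r_0+2$.

Let $h'$ be the second tuple. We may assume that it satisfies the multiplication table of $\grp h$, so that it generates a finite group. After a search for conjugators, each of $h,h'$ has $o$ as a center or lies in some $P_i$; in the latter case we choose a deep center in the horoball of $P_i$. Call a tuple \emph{short} if it generates a finite group $A$ with $|A|_o\le r$. Form a finite graph whose vertices are $h$, $h'$, and the short tuples of the same length. Join two tuples if they lie in some $P_i$ and are conjugate in $P_i$, or if they are conjugate by an element moving $o$ by at most $4r+20$. This graph is computable. We claim that $h$ and $h'$ are in the same component if they are conjugate.

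Suppose $h=gh'g\m$. Join the center of $\grp h$ to the $g$-translate of the center of $\grp{h'}$ by a geodesic $\gamma$. Each vertex $a$ of depth $0$ on $\gamma$ yields a short tuple $a\m ha$. These vertices cut $\gamma$ into edges of the Cayley graph and pieces contained in horoballs. If a piece reaches depth greater than $r$, then $h$ preserves its horoball, so the tuples associated to its two ends lie in some $P_i$ and are conjugate there. (The tuples associated to the ends of $\gamma$ are $h$ and $h'$.) Otherwise, if the piece has length $\ell$, its ends are at $S_i$-distance at most $2^r\ell$. Then $\ell\le2(r+\log_2\ell)+3$, whence $\ell\le4r+20$. This proves the claim.

The same argument shows that a conjugate of $h$ lying in $P_i$ is $P_i$-conjugate to $h$ or to a short tuple, which gives the representatives.
\end{proof}

\subsection{Isomorphisms between rigid groups}\label{ss_rigid}

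Let $R$ be non-elementary and hyperbolic relative to $\cQ$, with a marking $\bh$. We call $(R,\cQ,\bh)$ \emph{rigid} if $R$ does not split over elementary subgroups relative to $\cQ\cup\cH$. Let $E\subset R$ be the finite set consisting of the given generators of the groups in $\cQ\cup\cH$, and of the products of two generators of the same group.

\begin{thm}\label{thm_eff}
There is a procedure with the following properties. Its input is a given $(R,\cQ,\bh)$ as above, with generating set $S$, and integers $\delta,M,\tau\ge0$. It stops whenever $(R,\cQ,\bh)$ is rigid. If it stops, it returns an integer $L$ such that every $(\delta,M)$-tame action of $R$ with $\tau(g)\le\tau$ for all $g\in E$ has a vertex $x$ with $|S|_x\le L$.
\end{thm}

The proof is in Section \ref{s_eff}.

\begin{cor}\label{cor_semi}
Rigidity is semi-decidable.
\end{cor}

\begin{proof}
Run the procedure with $\delta=M=\tau=0$. If $R$ is not rigid, it acts on a tree as in the theorem with no global fixed point. Some element of $S\cup S^2$ is then hyperbolic, and subdividing edges makes $\min_x|S|_x$ arbitrarily large. So the procedure cannot stop.
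\end{proof}

Let $(R,\cQ)$ and $(R',\cQ')$ be given. A \emph{candidate} is a pair of substitutions $\varphi$, from $S$ to words in $S'$, and $\psi$, from $S'$ to words in $S$, such that:
\begin{itemize}
\item $\varphi$ and $\psi$ send the finitely many given relators to trivial elements, and $\psi\varphi(s)=s$, $\varphi\psi(s')=s'$ hold in $R$ and $R'$ for all generators;
\item $\varphi(S_i)$ lies in a conjugate $g_iQ'_ig_i\m$, and $\psi(S'_i)$ lies in a conjugate of $Q_i$.
\end{itemize}
It is \emph{genuine} if $\varphi$ defines an isomorphism $(R,\cQ)\to(R',\cQ')$.

\begin{lem}\label{lem_gen}
A candidate is genuine if and only if each map $S_i\to\varphi(S_i)$ extends to an injective homomorphism $Q_i\to R'$. In particular, failure to be genuine is semi-decidable.
\end{lem}

\begin{proof}
If these extensions exist, $\varphi$ defines a homomorphism which is injective on conjugates of $Q_i$. Since $\varphi\psi(S'_i)=S'_i$, the tuple $\psi(S'_i)$ satisfies all relations of $S'_i$. So $\psi$ defines a homomorphism, inverse to $\varphi$. The group $g_iQ'_ig_i\m$ contains $\varphi(Q_i)$ and is contained in a conjugate of $\varphi(Q_i)$. They are equal by almost malnormality. The converse is clear. The condition fails if and only if some word is trivial on exactly one of $S_i$ and $\varphi(S_i)$.
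\end{proof}

\begin{prop}\label{prop_list}
Given two rigid triples $(R,\cQ,\bh)$ and $(R',\cQ',\bh')$, one can compute a finite list of candidates such that every isomorphism between the triples is, up to conjugacy, defined by one of them.
\end{prop}

\begin{proof}
An isomorphism $\alpha$ makes $R$ act on the cusped graph of $R'$. This action is tame with computable constants, because $\alpha$ matches elementary subgroups. For $g\in E$, the element $\alpha(g)$ is parabolic or conjugate to a known element, so its translation length has a known bound. Theorem \ref{thm_eff} gives $L$, independent of $\alpha$, with $|\alpha(S)|_x\le L$ for some $x$. As $R'$ is not parabolic, $x$ has depth at most $L$. After conjugating $\alpha$, we have $|\alpha(S)|_o\le3L$. So $\alpha$ is given by a substitution $\varphi$ from a computable finite list.

By symmetry, $\alpha\m(S')=g\psi_0(S')g\m$ for some $g\in R$, with $\psi_0$ in a computable finite list. Then $S=g\,\psi_0\varphi(S)\,g\m$, so $g$ lies in a computable finite set by Lemma \ref{lem_conj}. We obtain a finite list of pairs $(\varphi,\psi)$, one of which defines $(\alpha,\alpha\m)$.

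Discard the pairs failing the first condition in the definition of a candidate. For the second, run the first three procedures of Lemma \ref{lem_types} in parallel on each $\varphi(S_i)$. One of them stops. If we learn that $\grp{\varphi(S_i)}$ is finite, contains a loxodromic element, or is conjugate into $Q'_j$ with $j\ne i$, the pair is not $(\alpha,\alpha\m)$ and we discard it. Otherwise we have found $g_i$. Treat $\psi$ in the same way.
\end{proof}

If the given relators are finite presentations, $\varphi$ and $\psi$ are homomorphisms and all candidates are genuine. We get:

\begin{cor}\label{cor_rigid}
Given two rigid pairs $(R,\cQ)$ and $(R',\cQ')$, with finite presentations of $R$ and $R'$, one can list all isomorphisms between them up to conjugacy. \qed
\end{cor}

Repetitions in this list can be removed by Lemma \ref{lem_conj}, so $\Out(R;\cQ)$ is computable.

\section{The canonical JSJ decomposition}\label{s_jsj}

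In this section $G$ is non-elementary and hyperbolic relative to $\cP$, with a marking $\bh$. An \emph{elementary tree} is a tree relative to $\cP\cup\cH$ with elementary edge stabilizers. A subgroup is \emph{universally elliptic} if it is elliptic in all elementary trees. This property passes to subgroups and to overgroups of finite index.

\begin{thm}[{\cite[Subsection 3.3]{GL15}}]\label{thm_can}
If $G$ is one-ended relative to $\cP\cup\cH$, there is a minimal elementary tree $\Tcan$, with a bipartition $V_0\sqcup V_1$ of its vertices, such that:
\begin{enumerate}
\item Edge stabilizers are infinite, finitely generated and universally elliptic, and $\Tcan$ dominates every elementary tree with universally elliptic edge stabilizers.
\item The stabilizers of vertices in $V_1$ are pairwise distinct maximal elementary subgroups.
\item For $v\in V_0$, the group $G_v$ is non-elementary. If it is not universally elliptic, it is part of a Fuchsian pair. In that case incident edge stabilizers are boundary subgroups, every infinite conjugate of a member of $\cP\cup\cH$ contained in $G_v$ lies in a boundary subgroup, and every boundary subgroup is an incident edge stabilizer or contains such a conjugate.
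\end{enumerate}
\end{thm}

Call an infinite maximal elementary subgroup \emph{anchored} if it contains an infinite conjugate of a member of $\cP\cup\cH$, and \emph{unanchored} otherwise. Anchored subgroups are universally elliptic. If one of them is not a vertex stabilizer of $\Tcan$, it fixes a unique vertex, which is in $V_0$, and we attach there a new terminal vertex with this stabilizer. We put the new vertices in $V_1$, and denote the resulting tree by $T^+$.

\subsection{Standard trees}

We characterize $T^+$ by conditions which can be verified one vertex at a time. Criteria of this kind appear in \cite{DGr08,DG11,DT19,Bar18}. Consider a bipartite tree $T$ relative to $\cH$, with finitely many orbits of edges, such that:
\begin{enumerate}
\item[(S1)] Edge stabilizers are infinite and finitely generated, and stabilizers of vertices in $V_0$ are non-elementary.
\item[(S2)] $G$ is hyperbolic relative to a family $\hat\cP$ consisting of one stabilizer for each orbit in $V_1$, and $\hat\cP$ is made of $\cP$ and of virtually cyclic groups.
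\item[(S3)] Each infinite elementary group in $\cH$ fixes a vertex of $V_1$.
\end{enumerate}

The families $\cP$ and $\hat\cP$ define the same elementary subgroups. Stabilizers of distinct vertices of $V_1$ have finite intersection, so an infinite subgroup of $G_y$, with $y\in V_1$, fixes no point outside the star of $y$. For $x\in V_0$, the group $G_x$ is relatively quasiconvex in $(G,\hat\cP)$ by \cite[Proposition 3.4]{GL15}, and is therefore hyperbolic relative to $\Inc_x$ by \cite[Theorem 9.1]{Hru10}.

We mark $G_x$ by the family $\bh_x$ containing a conjugate of each $h_j$ such that $H_j$ is non-elementary and fixes a vertex in the orbit of $x$. We call $x$ \emph{rigid} if $(G_x,\Inc_x,\bh_x)$ is rigid, and \emph{Fuchsian} if $\bh_x$ is empty and $(G_x,\Inc_x)$ is a Fuchsian pair. By (F2), a Fuchsian vertex is rigid exactly when it has no essential geodesic; otherwise we call it \emph{flexible}. A vertex $y\in V_1$ is \emph{unanchored} if $G_y$ is.

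\begin{dfn}
The tree $T$ is \emph{standard} if it satisfies (S1)--(S3) and:
\begin{enumerate}
\item[(S4)] Each vertex of $V_0$ is rigid or Fuchsian.
\item[(S5)] Each unanchored vertex has at least two neighbors. If it has exactly two, they are not both Fuchsian.
\end{enumerate}
\end{dfn}

\begin{lem}\label{lem_exist}
If $G$ is one-ended relative to $\cP\cup\cH$, then $T^+$ is standard.
\end{lem}

\begin{proof}
Conditions (S1)--(S3) follow from Theorem \ref{thm_can}, since maximal loxodromic subgroups may be added to a parabolic structure \cite[Subsection 3.1]{GL15}. An elementary splitting of $G_x$ relative to $\Inc_x$ and $\bh_x$ may be used to refine $T^+$, so $x$ is rigid if $G_x$ is universally elliptic. The other vertices of $V_0$ are Fuchsian by Assertion 3 of the theorem.

An unanchored vertex $y$ lies in the minimal tree $\Tcan$, so it has at least two neighbors. Suppose that it has exactly two, both Fuchsian. Collapse all edges incident to the orbit of $y$, and let $v$ be the image of $y$. Glue together the surfaces $\tilde\Sigma_x$ of the vertices $x\in V_0$ mapping to $v$, along the boundary lines corresponding to collapsed edges. This can be done equivariantly, because $G_y$ acts properly and cocompactly on a line, and any two such actions of a two-ended group are topologically conjugate. We obtain a simply connected surface with a proper cocompact action of $G_v$. So $(G_v,\Inc_v)$ is a Fuchsian pair in which $G_y$ stabilizes an essential geodesic. By (F3), we may refine at $v$ to get an elementary tree in which $G_y$ is not elliptic. But $G_y$ contains an edge stabilizer of $\Tcan$ with finite index, a contradiction.
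\end{proof}

The next lemma is a relative form of results of Wilton \cite{Wil12} and Touikan \cite{Tou15}.

\begin{lem}\label{lem_one}
If there is a standard tree $T$, then $G$ is one-ended relative to $\cP\cup\cH$.
\end{lem}

\begin{proof}
Let $U$ be a tree relative to $\cP\cup\cH$ with finite edge stabilizers. By (S4) and (F1), each $G_x$ with $x\in V_0$ is one-ended relative to $\Inc_x$ and $\bh_x$. So if all groups $G_y$, $y\in V_1$, are elliptic in $U$, all vertex stabilizers of $T$ are. As edge stabilizers of $T$ are infinite, they all fix the same point, and $U$ is trivial.

Suppose that some $G_y$ is not elliptic. Such a vertex $y$ is unanchored, and $G_y$ acts properly and cocompactly on a line $\ell_y\subset U$. Fix an edge $\varepsilon$ on one of these lines, and let $Y=\{y\mid\varepsilon\subset\ell_y\}$. This set is finite, because $G_\varepsilon$ is finite and there are finitely many orbits of pairs $(y,\varepsilon')$ with $\varepsilon'\subset\ell_y$. Let $y$ be an extremal point of the convex hull of $Y$ in $T$. By (S5) there is an edge $e=xy$ outside this hull. Then $y$ is the only neighbor of $x$ in $Y$. It follows that each edge in the orbit $G_x\varepsilon$ lies on $\ell_{y'}$ for exactly one neighbor $y'$ of $x$, and that $y'\in G_xy$.

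Remove the open edges in $G_x\varepsilon$ from $U$. Form a bipartite graph whose vertices are the remaining components and the points $y'\in G_xy$, joining $y'$ to the components met by $\ell_{y'}$. It is a tree, since each removed edge lies on exactly one of these lines. The stabilizer in $G_x$ of an edge at $y'$ preserves a compact segment of $\ell_{y'}$, so is finite. The infinite group $G_e$ fixes only $y$, whose stabilizer is $G_e\neq G_x$, so $G_x$ has no fixed point. Every other group in $\Inc_x$, and every tuple in $\bh_x$, fixes a vertex of $U$ or preserves a line with no removed edge, hence fixes a component. This contradicts the relative one-endedness of $G_x$.
\end{proof}

\begin{prop}\label{prop_uniq}
Every standard tree $T$ is equivariantly isomorphic to $T^+$.
\end{prop}

\begin{proof}
The tree $T^+$ exists by Lemma \ref{lem_one}. Its vertex stabilizers are universally elliptic, except at flexible vertices. Refine $T^+$ at each flexible vertex $v$ using the minimal subtree of $G_v$ in $T$, which is a point or is dual to a family of essential geodesics by (F2). We get a tree $\hat T$ with infinite edge stabilizers, and an equivariant map $f:\hat T\to T$ which is linear on edges.

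The image of $f$ is an invariant subtree, so it contains $V_0(T)$. By (S5), it contains all edges at unanchored vertices. Thus:
\begin{itemize}
\item[$(*)$] each edge at an unanchored vertex $y$ of $T$ lies in the image of an edge $\hat e$ of $\hat T$, and $G_{\hat e}$ has finite index in $G_y$.
\end{itemize}

$\bullet$ We first show that $G_y$ is universally elliptic for all $y\in V_1(T)$. Suppose not. Then $y$ is unanchored, and no finite index subgroup of $G_y$ fixes an edge of $T^+$. So the edge $\hat e$ in $(*)$ is dual to a geodesic in some $\tilde\Sigma_v$, and both $v$ and the geodesic are determined by $y$. The endpoints of $\hat e$ are regions $Z,Z'\subset\tilde\Sigma_v$. Their stabilizers are non-elementary, so they map to vertices $x,x'\in V_0(T)$. The segment $[x,x']$ contains all edges at $y$, and lies in the star of $y$ because $G_{\hat e}$ fixes it. So $x$ and $x'$ are the only neighbors of $y$. By (S4) and (S5), we may assume that $x$ is rigid and not Fuchsian.

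Let $y'$ be a neighbor of $x$, and $C=G_x\cap G_{y'}$. If $y'$ is anchored, $C$ fixes a vertex of $\hat T$ coming from $V_1(T^+)$. If not, a finite index subgroup of $C$ fixes an edge of $\hat T$ by $(*)$. In both cases $C$ is elliptic in $\hat T$. By rigidity $G_x$ is elliptic in $\hat T$, so it equals the stabilizer $G_Z$ of $Z$. In particular $\bh_x$ is empty.

In both cases, moreover, an infinite subgroup of $C$ fixes a point of $\hat T$ other than $Z$. It then fixes an edge at $Z$, so it stabilizes a boundary line of $Z$. Being maximal elementary in $G_Z$, the group $C$ is the full stabilizer of this line. Hence $\Inc_x$ is a subfamily of the boundary family of $Z$. It is the whole family by (F1) and rigidity. So $x$ is Fuchsian, a contradiction.

$\bullet$ It follows that $T^+$ dominates $T$. Conversely, the stabilizers of rigid vertices of $T$ and of vertices in $V_1(T)$ are now known to be universally elliptic. If the stabilizer of a flexible vertex of $T$ were not elliptic in $T^+$, an edge stabilizer of $T^+$ would contain an infinite subgroup stabilizing one of its essential geodesics, by (F2). By (F3), this edge stabilizer would not be universally elliptic. So $T$ and $T^+$ have the same elliptic subgroups.

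$\bullet$ A standard tree is determined by its elliptic subgroups. Indeed, $V_0$ is the set of maximal non-elementary elliptic subgroups. The set $V_1$ consists of the maximal elementary subgroups which are anchored or have infinite intersection with two members of $V_0$. A member of $V_0$ and a member of $V_1$ are adjacent when their intersection is infinite.
\end{proof}

\subsection{Computing the standard tree}

\begin{thm}\label{thm_jsj}
Let $(G,\cP,\bh)$ be given, with a finite presentation of $G$, and assume that one can decide whether finitely generated subgroups of the $P_i$'s are finite. There is a procedure which stops if and only if $G$ is non-elementary and one-ended relative to $\cP\cup\cH$. It returns a diagram for the standard tree, in which each $P_i$ and each $h_j$ is placed at a vertex. It tells which vertices are rigid, and gives presentations for the flexible vertex groups, their incident edge groups, and the groups in $\hat\cP\setminus\cP$.
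\end{thm}

\begin{proof}
Enumerate bipartite diagrams, together with conjugators and words which identify each $P_i$ with the group of a vertex in $V_1$ and place each $h_j$ at a vertex. By Lemmas \ref{lem_exist} and \ref{lem_one}, it suffices to show that one can semi-decide whether such data describe a standard tree, with the infinite elementary $H_j$'s placed in $V_1$.

$\bullet$ \emph{Conditions (S1)--(S3).} Use Lemma \ref{lem_types} to verify that the remaining groups carried by $V_1$ are virtually cyclic and contain a loxodromic element, that groups carried by $V_0$ are non-elementary, and that each $H_j$ placed in $V_0$ is finite or non-elementary. Finiteness is then decidable for subgroups of the groups carried by $V_1$. So we can check that edge groups are infinite, and find which vertices are anchored. Condition (S2) is verified by Lemma \ref{lem_delta}.

$\bullet$ \emph{Condition (S4).} By Lemma \ref{lem_diag}, each pair $(G_x,\Inc_x)$ is given in the sense of Section \ref{s_rh}. So rigidity of $x$ is semi-decidable by Corollary \ref{cor_semi}.

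To verify that $(G_x,\Inc_x)$ is a Fuchsian pair, search for a Fuchsian pair $(R,\cB)$ and a factorization $\grp{S_x\mid R_x}\twoheadrightarrow R\to G_x$, such that the tuples $S_e$ generate representatives of the distinct conjugacy classes of boundary subgroups, all classes occur, and the fiber injects into $G_x$. Each boundary subgroup then has infinite image in $G_x$, so it injects. By Lemma \ref{lem_diag}, $R=G_x$. By (F4), we also learn whether $x$ is flexible.

$\bullet$ \emph{Condition (S5).} The number of neighbors of an unanchored vertex $y$ is a sum of indices $[G_y:G_e]$, so it is computable. It remains to semi-decide that a rigid vertex $x$, with $\bh_x$ empty, is \emph{not} Fuchsian.

Compute $M_0$ for $(G_x,\Inc_x)$ as in Lemma \ref{lem_fin}. If $x$ is Fuchsian, its fiber lies in all boundary subgroups, so has order at most $M_0$. A finite subgroup of larger order lies in a boundary subgroup, so has order at most $2M_0$. Thus $(G_x,\Inc_x)$ is isomorphic to a member of a computable finite list of rigid Fuchsian pairs. Apply Proposition \ref{prop_list} to each of them, with all orderings of the boundary family. The vertex $x$ is not Fuchsian if and only if none of the resulting candidates is genuine, and this is semi-decidable by Lemma \ref{lem_gen}.
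\end{proof}

\section{The isomorphism problem}\label{s_iso}

We prove Theorem \ref{i_main}. Let $(G,\cP,\bh)$ and $(G',\cP',\bh')$ be as in its statement. By Lemma \ref{lem_types} and hypothesis (b), we can determine whether $H_j$ is finite, infinite and elementary, or non-elementary. We may assume that $H_j$ and $H'_j$ are always of the same kind.

\subsection{One-ended groups}\label{ss_one}

Assume that both groups are non-elementary and relatively one-ended. Compute their standard decompositions $\Lambda$ and $\Lambda'$. We regard an edge group as a subgroup of the groups at both its endpoints. Let $v_j$ be the vertex at which $h_j$ is placed.

By Proposition \ref{prop_uniq}, an isomorphism of triples induces an isomorphism of standard trees. By Bass--Serre theory, the triples are therefore isomorphic if and only if there exist:
\begin{itemize}
\item a graph isomorphism $\Lambda\to\Lambda'$, written $v\mapsto v'$ and $e\mapsto e'$, which preserves the bipartition and the set of rigid vertices, and sends the vertex of $P_i$ to that of $P'_i$;
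\item isomorphisms $\alpha_v:G_v\to G'_{v'}$ and $\alpha_e:G_e\to G'_{e'}$, such that $\alpha_v$ agrees with $\alpha_e$ on each incident edge group up to conjugacy in $G'_{v'}$, and $\alpha_{v_j}(h_j)$ is conjugate to $h'_j$ in $G'$.
\end{itemize}
We try each graph isomorphism in turn. A non-elementary subgroup fixes at most one vertex of the standard tree, and an infinite elementary subgroup fixes at most one vertex of $V_1$. So, when $H_j$ is infinite, we may assume that $h'_j$ is placed at $v'_j$, and the last condition means conjugacy in the vertex group.

\paragraph{Targets for the marking.}
Suppose that $v_j$ is not rigid. We compute a finite set $W_j$ of tuples of $G'_{v'_j}$ representing, up to conjugacy in this group, all $G'$-conjugates of $h'_j$ that it contains. If $H_j$ is infinite, $W_j=\{h'_j\}$. If $H_j$ is finite and $v_j\in V_1$, apply Lemma \ref{lem_fin} to $(G',\hat\cP')$. If $H_j$ is finite and $v_j$ is flexible, list the finite subgroups of the hyperbolic group $G'_{v'_j}$ up to conjugacy, and test their tuples using Lemma \ref{lem_fin}.

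\paragraph{Targets for edge groups.}
Each edge has exactly one endpoint $x\in V_0$. We make one of finitely many choices at each such vertex.

If $x$ is rigid, choose a candidate $\varphi_x$ in the list which Proposition \ref{prop_list} provides for $(G_x,\Inc_x,\bh_x)$ and $(G'_{x'},\Inc_{x'},\bh'_{x'})$. We require that $\varphi_x(h_j)$ be conjugate to $h'_j$ in $G'$ whenever $v_j=x$. This is decidable by Lemmas \ref{lem_conj} and \ref{lem_fin}, as $H'_j$ is non-elementary or finite. For each edge $e$ at $x$, the candidate provides a tuple $u_e=g_e\m\varphi_x(S_e)g_e$ in $G'_{e'}$.

If $x$ is flexible, its incident edge groups are virtually cyclic. For each of them, choose one of the finitely many isomorphisms $G_e\to G'_{e'}$ up to conjugacy, and let $u_e$ be the image of $S_e$.

\paragraph{The test.}
For each vertex $v$ which is flexible or in $V_1$, ask whether some isomorphism $G_v\to G'_{v'}$ sends each incident $S_e$ to a conjugate of $u_e$, and each $h_j$ placed at $v$ to a conjugate of a member of $W_j$. The two groups are both in $\cC$ or both hyperbolic, so this is decidable by hypothesis (a) and Theorem \ref{thm_DG}.

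We claim that the triples are isomorphic if and only if, for some choices, all answers are positive.

Suppose they are. Since each edge has an endpoint in $V_1$, each map $S_e\mapsto u_e$ extends to an injective homomorphism $\alpha_e$. By Lemma \ref{lem_gen}, all chosen candidates are genuine. In particular every $\alpha_e$ maps onto $G'_{e'}$, and we have the required data.

Conversely, given $\alpha_v$ and $\alpha_e$, we may conjugate so that $\alpha_x$ is one of the listed candidates at each rigid vertex. Since $G'_{e'}$ is its own normalizer in $G'_{x'}$, the tuple $u_e$ is conjugate to $\alpha_e(S_e)$ in $G'_{e'}$. At flexible vertices we choose the classes of the maps $\alpha_e$. All answers are then positive.

\subsection{Splittings over finite groups}

A \emph{Stallings--Dunwoody decomposition} relative to $\cP\cup\cH$ is a splitting over finite groups relative to this family, in which each vertex group is one-ended relative to the conjugates of members of $\cP\cup\cH$ that it contains. Such decompositions exist for finitely presented groups. One is \emph{reduced} if no edge with distinct endpoints carries the same group as one of them. Any two reduced ones differ by a sequence of slide moves (\cite{GL07}; see \cite[Subsections 2.3 and 2.5]{GL15}).

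\begin{prop}\label{prop_sd}
Under the hypotheses of Theorem \ref{thm_jsj}, one can compute a reduced Stallings--Dunwoody decomposition relative to $\cP\cup\cH$, with presentations of its vertex groups.
\end{prop}

\begin{proof}
Enumerate diagrams in which each $S_e$ lists a finite subgroup of $G$ and $R_v$ contains its multiplication table, with each $P_i$ and each $h_j$ placed at a vertex. Then $G_v=\grp{S_v\mid R_v}$ by Lemma \ref{lem_diag}, and $G_v$ is hyperbolic relative to the $P_i$'s placed at $v$ \cite[Lemma 3.5]{GL15}. It is relatively one-ended if and only if it is finite, or equals a $P_i$, or is virtually cyclic with an infinite $H_j$ placed at $v$, or has a standard tree. Each case is semi-decidable, so we eventually find a decomposition. We make it reduced by collapsing edges.
\end{proof}

\begin{cor}\label{cor_dec}
If in addition one can decide whether a finite set generates $P_i$, then one can decide whether $(G,\cP)$ is rigid.
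\end{cor}

\begin{proof}
By the proposition, we may assume that $G$ is non-elementary and relatively one-ended. It is then rigid if and only if its standard decomposition has a single vertex in $V_0$, this vertex is rigid, and each vertex in $V_1$ is terminal with group equal to its edge group.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{i_main}]
We adapt the argument used for hyperbolic groups in \cite{DG11}. Compute decompositions of $G$ and $G'$ as in Proposition \ref{prop_sd}. View each $h_j$ generating a finite group as a \emph{leg}: a half-edge carrying $H_j$, attached to the vertex at which $h_j$ is placed.

Keep the vertex groups of $G$ fixed, as well as the abstract finite groups carried by edges and legs. A \emph{gluing} assigns to each oriented edge or leg $e$ a vertex $v$ and an embedding $i_e:G_e\to G_v$, up to conjugacy in $G_v$. It determines a triple up to isomorphism. Suppose that $f\ne e,\bar e$ is an oriented edge at the same vertex as $e$, and that $i_e$ is conjugate to $i_f\circ\iota$ for some embedding $\iota:G_e\to G_f$. A \emph{slide} replaces $i_e$ by $i_{\bar f}\circ\iota$. This does not change the isomorphism type of the triple.

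Every embedding produced by slides is the composition of an initial embedding with an injection between two of our finite groups. So only finitely many gluings are reached. We can list them, since conjugacy of tuples generating finite subgroups of $G_v$ is decidable by Lemma \ref{lem_fin}.

An isomorphism of triples pulls the decomposition of $G'$ back to a reduced Stallings--Dunwoody decomposition of $G$, which is reached by slides of edges. A leg can then be slid along the segment joining any two fixed vertices of its group. Hence the triples are isomorphic if and only if a gluing in our list is isomorphic to the gluing of $G'$.

To decide this, try all isomorphisms of the underlying graphs and all isomorphisms of edge groups. What remains is, at each vertex, an isomorphism problem for $G_v$ with its parabolic subgroups, marked by the tuples $h_j$ attached to $v$ and by the lists of elements of the incident edge groups. Adding finite subgroups to a marking does not affect relative one-endedness. So this problem is solved in Subsection \ref{ss_one} if $G_v$ is non-elementary, by hypothesis (a) if $G_v$ is some $P_i$, and by Theorem \ref{thm_DG} if $G_v$ is virtually cyclic.
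\end{proof}

\section{Polycyclic parabolic subgroups}\label{s_poly}

\begin{thm}\label{thm_poly}
The marked isomorphism problem is solvable for virtually polycyclic groups.
\end{thm}

In a virtually polycyclic group one can compute presentations of subgroups, centralizers, normalizers and the Fitting subgroup, and decide membership and conjugacy of tuples and of subgroups \cite{BCRS91,GS78}. As in \cite{Seg90,DT19}, we reduce to orbit problems for arithmetic groups. The additional difficulty is that the conjugators of the tuples range over a group which is not arithmetic.

\subsection{An orbit problem}

An arithmetic group $\Gamma$ is \emph{explicit} if we have equations for a linear algebraic $\Q$-group $\bG$, a membership test for $\Gamma\subset\bG(\Z)$, and a bound for its index.

\begin{thm}[Grunewald--Segal \cite{GS80}]\label{thm_GS}
Given an explicit arithmetic group $\Gamma\subset\bG$, and formulas for an algebraic action of $\bG$ on an affine variety, defined over $\Q$, one can decide whether two rational points are in the same $\Gamma$-orbit.
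\end{thm}

\begin{lem}\label{lem_orbit}
Let $\Gamma\subset\bG$ be explicit, and let $\rho:\bG\to GL_n$ be a given $\Q$-representation with $\rho(\Gamma)\subset GL_n(\Z)$. Let $C$ be a virtually polycyclic group with a given linear action on $\Z^n$ normalizing $\rho(\Gamma)$ and $\rho(\bG)$. For $a,b\in\Z^n$, one can decide whether $b\in\Gamma Ca$.
\end{lem}

\begin{proof}
Compute by elimination the Zariski closures $Z_a,Z_b\subset\C^n$ of the $\bG$-orbits of $a$ and $b$, and $D$ such that both are defined by equations of degree at most $D$. Let $J$ be the lattice of integral polynomials of degree at most $D$, and let $J_a,J_b\subset J$ consist of those vanishing on $Z_a,Z_b$. An element of $C$ sends $Z_a$ to $Z_b$ if and only if it sends $J_a$ to $J_b$. This is a question about conjugacy of subgroups in the virtually polycyclic group $J\rtimes C$. If there is no such element, then $b\notin\Gamma Ca$. Otherwise we may assume $Z_a=Z_b$, and compute generators for the stabilizer $C_1$ of $J_a$ in $C$. Now $b\in\Gamma Ca$ if and only if $b\in\Gamma C_1a$.

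We show that $\Gamma C_1a$ is a finite union of $\Gamma$-orbits. Write $\bar\bG=\rho(\bG)$, and let $\bL\subset GL_n$ be the $\Q$-group of matrices normalizing $\bar\bG$ and preserving $Z_a$. It preserves the unique dense $\bG$-orbit in $Z_a$, so $\bL=\bar\bG\bL_a$, with $\bL_a$ the stabilizer of $a$. Surjective $\Q$-morphisms send arithmetic subgroups to arithmetic subgroups \cite{Bor66}. Applying this to $\bG\to\bar\bG$ and to $\bar\bG\rtimes\bL_a\to\bL$, we see that $\rho(\Gamma)$ has finite index in $\bar\bG(\Z)$, and that $\bar\bG(\Z)\bL_a(\Z)$ has finite index in $\bL(\Z)$. Since $\bar\bG(\Z)$ is normal in $\bL(\Z)$, the set $\bL(\Z)a$ is a finite union of $\Gamma$-orbits. It contains $\Gamma C_1a$.

Starting from $a$, apply the generators of $C_1$ repeatedly, using Theorem \ref{thm_GS} to recognize $\Gamma$-orbits already met. This terminates with a list of all $\Gamma$-orbits in $\Gamma C_1a$, and we compare $b$ with each.
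\end{proof}

\subsection{Proof of Theorem \ref{thm_poly}}

Let $P$ be virtually polycyclic, with Fitting subgroup $F$. Let $N=F^k$ be the subgroup generated by $k$-th powers, with $k\geq1$ minimal such that it is torsion-free. It has finite index in $F$, so $Q=P/N$ is virtually abelian. Let $A=Q^l$, with $l\ge1$ minimal such that it is free abelian. These groups are computable and are respected by isomorphisms. Define $N',Q',A'$ similarly for the second group $P'$. By \cite{GS80} we can decide whether $N$ and $N'$ are isomorphic, so we identify them.

\paragraph{Isomorphisms between the quotients.}
We compute a finite list containing, up to conjugacy, every isomorphism $Q\to Q'$ induced by an isomorphism $P\to P'$.

Let $\chi_1,\dots,\chi_d$ be the weights of $A$ on $N^{ab}\otimes\C$. The elements of $A$ on which all weights equal $1$ form a normal subgroup of $Q$. Its preimage in $P$ acts unipotently on $N^{ab}\otimes\C$, hence on the Lie algebra of $N$, and is abelian modulo $N$. So this preimage is nilpotent, and lies in $F$. As $F/N$ is finite, $(\chi_1,\dots,\chi_d)$ is injective on $A$.

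The numbers $\chi_i(a)$ are the roots of a monic integral polynomial of degree $d$, so only finitely many $a\in A$ have all $|\chi_i(a)|$ below a given bound. Thus $a\mapsto(\log|\chi_i(a)|)_i$ embeds $A$ as a discrete subgroup of $\R^d$. By numerical approximation of this linear map, we can list the elements of $A$ with a prescribed characteristic polynomial. The same holds for $A'$. Isomorphisms preserve characteristic polynomials, so we get a finite list of possible maps $A\to A'$.

Fix one of them, and an isomorphism of finite groups $Q/A\to Q'/A'$. The compatible isomorphisms $Q\to Q'$ are the solutions of a linear system over $\Z$. If there are any, they form a principal homogeneous space under $Z^1(Q/A,A')$, and coboundaries act by conjugation. Since $H^1(Q/A,A')$ is finite, we obtain the desired list.

\paragraph{Lifting.}
Identify $Q'$ with $Q$ by a map from the list. Fix a presentation $Q=\grp{x_1,\dots,x_r\mid w_1,\dots,w_s}$, and let $\bN$ be the complex Malcev completion of $N$. An extension of $Q$ by $N$, with chosen lifts of the $x_i$'s, is described by a point of $\Aut(\bN)^r\times\bN^s$: the actions of the lifts and the values of the relators. Changing the lifts and applying automorphisms of $\bN$ defines an algebraic action of $\bN^r\rtimes\Aut(\bN)$ on this variety. The subgroup $N^r\rtimes\Aut(N)$ is an explicit arithmetic group \cite{GS80,DT19}.

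There is an isomorphism $P\to P'$ inducing the identity on $Q$ if and only if the points describing $P$ and $P'$ are in the same orbit of this subgroup. We decide this by Theorem \ref{thm_GS}. If there is one, we find it and identify $P'$ with $P$.

The stabilizer of the point describing $P$ is the group $\Aut_Q(P)$ of automorphisms inducing the identity on $Q$. It is an explicit arithmetic subgroup of the algebraic stabilizer $\mathbf A$. The latter acts by automorphisms on the extension $\bN P$ of $Q$ by $\bN$.

\paragraph{The markings.}
It remains to decide whether some $\alpha\in\Aut_Q(P)$ sends each $h_j$ to a conjugate of $h'_j$. The images of $h_j$ and $h'_j$ in $Q$ must be conjugate, and we may assume that they are equal. The conjugator must then lie in the preimage $C_j\subset P$ of their centralizer.

Put $C=C_1\times\dots\times C_q$, and consider $\Gamma=N^q\rtimes\Aut_Q(P)\subset\bG=\bN^q\rtimes\mathbf A$. These groups act on markings, the $j$-th factor of $C$ or $\bN^q$ conjugating the $j$-th tuple. The group $C$ normalizes $\Gamma$ and $\bG$, because $\mathbf A$ acts trivially on $Q$. We must decide whether $\bh'\in\Gamma C\bh$.

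Let $m$ be the total length of $\bh$. The markings congruent to $\bh$ modulo $N$ are the products $u\bh$ with $u\in N^m$. The formula $\alpha(u\bh)=\alpha(u)\cdot\alpha(\bh)\bh\m\cdot\bh$, and its analogue for conjugations, show that $\Gamma$ and $C$ act on $N^m$ by automorphisms composed with right translations. Such maps act linearly on the lattice obtained from $\Z[N^m]/I^{t+1}$ by killing torsion, where $I$ is the augmentation ideal and $t$ is the nilpotency class of $N$. The group $N^m$ embeds equivariantly in this lattice, and the action of $\Gamma$ extends to a computable $\Q$-representation of $\bG$ (see \cite[Chapters 5 and 6]{Seg83}). We conclude by Lemma \ref{lem_orbit}. \qed

\subsection{Proof of Theorem \ref{i_poly}}

\begin{cor}\label{cor_poly}
The marked isomorphism problem is solvable in the class of groups which are hyperbolic relative to virtually polycyclic subgroups. Only finite presentations and markings are needed as input.
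\end{cor}

\begin{proof}
Let $G$ be in this class. Since virtually polycyclic groups are residually finite, every non-trivial element of $G$ survives in a hyperbolic Dehn filling \cite{Osi07}. Hyperbolic quotients can be enumerated, with solutions to their word problems \cite{Pap96}. This solves the word problem in $G$ uniformly. By \cite[Theorem 3]{DG13}, we can then find virtually polycyclic subgroups relative to which $G$ is hyperbolic, with presentations.

Remove those which are virtually cyclic; this preserves relative hyperbolicity. The remaining ones represent the conjugacy classes of maximal virtually polycyclic subgroups which are not virtually cyclic, so every isomorphism respects them up to order. Apply Theorem \ref{i_main} for each ordering. Hypothesis (a) is Theorem \ref{thm_poly}, and (b) holds by \cite{BCRS91}.
\end{proof}

\section{Rigid groups have computably bounded actions}\label{s_eff}

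We prove Theorem \ref{thm_eff}, with the notation of Subsections \ref{ss_tame} and \ref{ss_rigid}. The only input from Rips theory is the following.

\begin{thm}[{\cite[Corollary 9.10]{GL15}}]\label{thm_rips}
Let $R$ be hyperbolic relative to a finite family $\cQ$ of finitely generated proper subgroups, and let $\cH$ be a finite family of finitely generated subgroups. Suppose that $R$ acts on an $\R$-tree with no global fixed point, with elementary arc stabilizers, and with all groups in $\cQ\cup\cH$ elliptic. Then $R$ splits over an elementary subgroup relative to $\cQ\cup\cH$.
\end{thm}

\subsection{A first-order theory}

We use a language with two sorts $K$ and $X$. It contains the language of ordered fields on $K$, a function $d:X\times X\to K$, a constant $p\in X$, and a function $X\to X$ for each letter in $S^{\pm1}$. A word acts by composition, and $|B|_x$ is definable for each finite set $B$ of words. Let $\mathcal T$ be the theory with the following axioms, where free variables are universally quantified.
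\begin{enumerate}
\item[(A1)] $K$ is an ordered field, and $d$ is a $K$-valued metric satisfying \eqref{eq_four}. For all $x,y$ there exists $z$ such that $2d(x,z)$ and $2d(z,y)$ are at most $d(x,y)+1$.
\item[(A2)] Each letter preserves $d$, and each word which is trivial in $R$ acts as the identity.
\item[(A3)] $|S|_p\le|S|_x$.
\item[(A4)] $d(x,g^2x)\le d(x,gx)+\tau+2\delta$, for each $g\in E$.
\item[(A5)] $d(x,y)\le c\,(|B|_x+|B|_y+\delta+1)$, for each $M$-wide set $B\subset R$.
\end{enumerate}

These axioms can be enumerated from the input, using the word problem and Lemma \ref{lem_types}. Hence so can their formal consequences. The procedure of Theorem \ref{thm_eff} is the following: \emph{enumerate the consequences of $\mathcal T$ until a sentence $|S|_p\le L$ appears, with $L$ an integer, and return $L$.}

The output is correct. Indeed, consider a $(\delta,M)$-tame action with $\tau(g)\le\tau$ for $g\in E$. Take $K=\Q$, let $X$ be the set of vertices, and let $p$ minimize the integer $|S|_x$. By \eqref{eq_tau} and \eqref{eq_wide} this is a model of $\mathcal T$, so $|S|_p\le L$.

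\subsection{Constructing an $\R$-tree}

It remains to show that $(R,\cQ,\bh)$ is not rigid if the procedure runs forever. In that case, by G\"odel's completeness theorem, each sentence $|S|_p>L$ holds in some model of $\mathcal T$. By the compactness theorem, there is a model $(K,X)$ in which $\lambda=|S|_p$ is greater than every integer.

Let $X_0$ be the set of $x\in X$ such that $d(p,x)/\lambda$ is bounded by an integer. It is $R$-invariant. For $x,y\in X_0$, let $\bar d(x,y)$ be the real number defined by the cut of $d(x,y)/\lambda$ in $\Q$. This is an $R$-invariant pseudo-metric. Let $T$ be the completion of the associated metric space. Dividing the axioms by $\lambda$ makes all additive constants disappear, and the resulting inequalities extend from $X_0$ to $T$ by continuity.

By (A1), $T$ is $0$-hyperbolic, and any two points of $X_0$ have a midpoint in $X_0$ for $\bar d$. Taking iterated midpoints and completing joins them by a geodesic. So $T$ is connected, and it is an $\R$-tree.

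By (A3), $|S|_x\ge1$ for all $x\in T$, so $R$ has no global fixed point.

By (A4), $\bar d(x,g^2x)\le\bar d(x,gx)$ for $g\in E$, so $g$ is elliptic. By Serre's lemma and the definition of $E$, every group in $\cQ\cup\cH$ is elliptic.

By (A5), an $M$-wide set $B$ satisfies $\bar d(x,y)\le c(|B|_x+|B|_y)$ on $T$, so it fixes at most one point. Every non-elementary subgroup contains an $M$-wide set, so arc stabilizers are elementary.

Theorem \ref{thm_rips} now shows that $(R,\cQ,\bh)$ is not rigid. This proves Theorem \ref{thm_eff}. \qed

\end{document}
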